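\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\hh}{\mathrm h}
\newcommand{\so}{\mathrm s}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Exact superdiffusive asymptotics and invariance principles for self-repellent Brownian polymers in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary self-repelling Brownian polymer in the plane, at arbitrary fixed interaction strength. T\'oth and Valk\'o bounded its variance between $t\log\log t$ and $t\log t$ in the sense of Laplace transforms, and conjectured the order $t(\log t)^{1/2}$. We prove this conjecture in real time, find the constant, and show that the rescaled path converges to Brownian motion. We obtain the same results for the non-isotropic polymer, whose variance has the conjectured order $t(\log t)^{2/3}$. The proofs use the resolvent method.
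\end{abstract}

\section{Introduction}

This paper is about two self-interacting motions in the critical dimension $d=2$:
\begin{itemize}
\item the \emph{self-repelling Brownian polymer} (SRBP), which is driven away from the places where it has spent much time;
\item its \emph{non-isotropic} version, in which only one coordinate feels the repulsion.
\end{itemize}
For both we determine the asymptotic variance and the scaling limit.

Motions of this kind were introduced in physics in \cite{APP}, and in probability in \cite{NRW,DR}. The SRBP is superdiffusive in $d=1$ \cite{TTV} and diffusive in $d\ge3$ \cite{HTV}. In $d=2$ a variance of order $t(\log t)^{\zeta}$ was predicted, without agreement on the exponent \cite{APP,OP}. T\'oth and Valk\'o \cite{TV} proved Laplace transform bounds corresponding to $t\log\log t$ and $t\log t$, with the better lower bound $t(\log t)^{1/2}$ in the non-isotropic case. They conjectured the exponents $1/2$ and $2/3$, respectively. Cannizzaro and Giles \cite{CG} proved an invariance principle at weak coupling, where the interaction is sent to zero with the scale. At fixed coupling the bounds of \cite{TV} have, to our knowledge, not been improved.

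More is known about related models. The main theorem of \cite{TV} also covers diffusion in the curl of the Gaussian free field. There the exponent $1/2$ was found in \cite{CHT}, the exact order in \cite{CMOW}, and the constant and a quenched invariance principle in \cite{ABK}, so we do not return to that model. The last two papers homogenize an elliptic equation in a fixed environment, which the polymer does not have. For asymmetric exclusion, the resolvent method of \cite{LQSY} led to the exponent $2/3$ in \cite{Yau}. Sharp constants and Gaussian limits were obtained for the stochastic Burgers equation by Cannizzaro, Moulard and Toninelli \cite{CMT}, who list the non-isotropic SRBP as an open problem, and for exclusion by Moulard \cite{Mou}.

The rest of the Introduction contains the definitions and the results. In Section \ref{s:fock} we describe the Fock space and reduce both theorems to the existence of approximate correctors. These are constructed in Section \ref{s:comp}, with the non-isotropic model treated last.

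\subsection{Notation}

The interaction $V:\R^2\to\R$ is a radial Schwartz function with
\[
\hat V(p)=\int e^{ip\cdot x}V(x)\,dx\ge0,\qquad \hat V(0)>0.
\]
Put $\gamma=\hat V^{1/2}/(2\pi)$. This function decays rapidly, and it is Lipschitz because $|\nabla\hat V|^2\le C\hat V$. We regard radial functions also as functions of the modulus. Put
\[
g(q)=\gamma(q)e(q),\qquad e(q)=q/|q|\ \text{ (isotropic)},\qquad e(q)=e_1\ \text{ (non-isotropic)}.
\]
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $V$.

\subsection{The processes}

Given an initial field $\omega$ and a standard planar Brownian motion $B$, the SRBP solves
\[
dX(t)=\Big(\omega(X(t))-\int_0^t\nabla V(X(t)-X(u))\,du\Big)dt+\sqrt2\,dB(t),\qquad X(0)=0 .
\]
In the non-isotropic model $\nabla V$ is replaced by $(\partial_1V,0)$, here and below, and $\omega_2\equiv0$.

\subsection{The environment process}

The drift field seen from the tip of the polymer,
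\[
\eta_t(x)=\omega(X(t)+x)-\int_0^t\nabla V(X(t)+x-X(u))\,du,
\]
is a Markov process. By \cite{HTV} and \cite[Section 1.3]{TV}, the centred Gaussian law $\mu$ with
\[
\int\omega_k(x)\omega_l(0)\,d\mu=\int e^{iq\cdot x}g_k(q)g_l(q)\,dq
\]
is stationary for it. (We keep track of the factors $2\pi$: the divergence of this covariance must equal $\nabla V$.) As in \cite{TV}, the field $\omega$ has law $\mu$ and is independent of $B$. With $\varphi_i(\omega)=\omega_i(0)$ we have
\[
X_i(t)=\sqrt2B_i(t)+\int_0^t\varphi_i(\eta_s)\,ds .
\]

\subsection{Superdiffusive asymptotics}

\begin{theorem}\label{thm:iso}
Let $X$ be the isotropic SRBP and $\Lambda=\big(\hat V(0)\log t/(4\pi)\big)^{1/2}$. As $t\to\infty$,
\[
\E|X(t)|^2=2\sqrt{\frac{\hat V(0)}{\pi}}\;t\sqrt{\log t}\,\Big(1+O\big((\log\log t)^{-1/5}\big)\Big).
\]
Moreover, $s\mapsto X(st)/\sqrt{2t\Lambda}$ converges in law in $C([0,\infty),\R^2)$ to standard Brownian motion.
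\end{theorem}

\noindent{\bf Remarks:}
(1) The Laplace transform of the variance, which \cite{TV} bounds between multiples of $\lambda^{-2}\log|\log\lambda|$ and $\lambda^{-2}|\log\lambda|$, is therefore asymptotic to $2(\hat V(0)/\pi)^{1/2}\lambda^{-2}|\log\lambda|^{1/2}$.
\\
(2) The results are averaged over $\omega$. We make no claim about the initial field $\omega\equiv0$.
\medskip

Our starting point is an explicit approximate solution of the resolvent equation with well separated momenta, in the manner of \cite{CMT}. In the isotropic model the bound on its error is no smaller than the main term. We therefore use it only for Fourier modes below a threshold close to $e^{-M}$. For the other modes we solve an equation exactly, and we join the two solutions by a two-scale expansion, as in \cite{CMOW}.

The obstacle is that a newly created mode can cancel the total momentum. This is the ``nuisance region'' of \cite{CG}. For the explicit solution it is harmless, because of a cancellation already used in \cite{TV}. For the exact solution we have to enforce that cancellation, which again produces errors as large as the main term. These errors, however, are attached to the scale $M$. Lemma \ref{l:root} will imply that a given solution of the adjoint equation detects them only for few values of $M$, and duality then finishes the proof.

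For the non-isotropic model the explicit solution is enough.

\begin{theorem}\label{thm:aniso}
Let $X$ be the non-isotropic SRBP and $\Lambda=\big(3\hat V(0)\log t/(8\pi)\big)^{2/3}$. As $t\to\infty$,
\[
\E X_1(t)^2=2t\Lambda\,\big(1+O((\log t)^{-1/7})\big).
\]
Moreover, $s\mapsto\big(X_1(st)/\sqrt{2t\Lambda},\,X_2(st)/\sqrt{2t}\big)$ converges in law in $C([0,\infty),\R^2)$ to standard Brownian motion.
\end{theorem}

\section{Fock space computations}\label{s:fock}

From now on $t$ is large and
\[
\lambda=1/t,\qquad L=\log t,\qquad \ell=\log L,\qquad K=L^\beta .
\]
A quantity is \emph{negligible} if it is $O(L^CK^{-c})$ with exponents $C,c>0$ independent of $\beta$. Only finitely many such estimates occur. We fix $\beta$ so large that all of them are $O(L^{-10})$. Note that $\log K\asymp\ell$.

\subsection{Spaces and operators}

We use the following description of the generator $G$ of $\eta$ on $L^2(\mu)$, from \cite{HTV} and \cite[Section 2.1]{TV}. For polynomials $\psi$ in the field,
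\begin{equation}\label{ito}
d\psi(\eta_t)=G\psi(\eta_t)\,dt+\sqrt2\,\nabla\psi(\eta_t)\cdot dB(t),\qquad G=-S+A,\quad A=A_+-A_+^* .
\end{equation}
Here $\nabla$ generates translations, $S=-\nabla\cdot\nabla$, $A_+=a^*\cdot\nabla$, and $a^*$ is Wick multiplication by $\omega(0)$. By approximation, \eqref{ito} holds for all $\psi\in\operatorname{Dom}S$ of finite degree, that is, with finite chaos expansion.

Write $\omega$ as a convolution of white noise, and take Fourier transforms of the chaos kernels \cite{Jan}. A random variable becomes a function of a finite set $\sigma\subset\R^2$ of \emph{particles}, square integrable for $d\sigma=\sum_n dq_1\cdots dq_n/n!$. Let $N$ be the number of particles and $P$ their sum, so that $\nabla=iP$. After multiplying each chaos by a power of $i$, we have
\[
S=|P|^2,\qquad A_+=a^*\cdot P,\qquad A_+^*=P\cdot a,\qquad\varphi_i=g_i\ \text{ (of degree one)},
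\]
\[
a^*\cdot F(\sigma)=\sum_{q\in\sigma}g(q)\cdot F(\sigma\setminus q),\qquad a\psi(\rho)=\int g(q)\psi(\rho\cup q)\,dq .
\]
These operators are real, and we work with real functions of $\sigma$. Conditional expectation given $\omega$ removes the configurations with a particle in $\{\gamma=0\}$. It commutes with all the operators above, so we may use the whole space $L^2(d\sigma)$.

For $\alpha\ge0$ write $\alpha(\rho)=\sum_{p\in\rho}\alpha(p)$. The identity $\int\sum_{q\in\sigma}k(\sigma\setminus q,q)\,d\sigma=\iint k\,dq\,d\rho$ and Schwarz's inequality give
\begin{equation}\label{cs}
\int\Big|\sum_{q\in\sigma}k(\sigma\setminus q,q)\Big|^2d\sigma\le\iint\Big(1+\frac{\alpha(\rho)}{\alpha(q)}\Big)k(\rho,q)^2\,dq\,d\rho .
\end{equation}
Unless another weight is named we take $\alpha=1$, which costs a factor $N+1$. Sums over pairs similarly cost $(N+2)^2$.

Put $H=\lambda-G$, $\jp P=(\lambda+|P|^2)^{1/2}$ and $\|\psi\|_\pm=\|\jp P^{\pm1}\psi\|$, and denote the corresponding spaces by $\cH_\pm$. Then
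\begin{equation}\label{crude}
\|a^*\cdot F\|_-^2\lesssim L\,\|(N+1)^{1/2}F\|^2 ,
\end{equation}
and $(\psi,H\psi)=\|\psi\|_+^2$ for $\psi\in\cH_+$ of finite degree.

\begin{lemma}\label{l:tail}
Let $f$ have degree at most $m$, and let $\phi$ solve $H\phi=f$ compressed to degrees at most $n_0$. Then $\Phi_n=\|\ind{N\ge n}\phi\|_+^2$ satisfies $\Phi_n\le C_m\Phi_0e^{-c\sqrt{n/L}}$, uniformly in $n_0$. This remains true if a nonnegative degree preserving form is added to both $H$ and $\|\cdot\|_+^2$.
\end{lemma}

\begin{proof}
For $n>m$, test with $\ind{N\ge n}\phi$. By \eqref{crude},
\[
\Phi_{n+1}\le\Phi_n=(\phi_n,A_+\phi_{n-1})\lesssim\sqrt{nL}\,(\Phi_{n-1}-\Phi_{n+1}).
\]
Now iterate.
\end{proof}

The error $A_+\phi_{n_0}$ of the compression thus tends to zero in $L^2$ as $n_0\to\infty$. So the finite degree elements of $\operatorname{Dom}S$ are a core for $G$. Fix $\varphi=\varphi_i$ and put $\chi=H^{-1}\varphi$. Passing to the limit gives
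\begin{equation}\label{chi}
\|\chi\|_+^2=(\varphi,\chi),\qquad \|\psi-\chi\|_+\le\|H\psi-\varphi\|_-
\end{equation}
for $\psi\in\cH_+$ of finite degree.

On the core, $G+G^*=-2S$. The forward--backward martingale decomposition (see \cite{KLO}) and the Burkholder inequality therefore give, for $f\in L^2(\mu)$ of finite degree and $p=2,4$,
\begin{equation}\label{max}
\Big\|\sup_{u\le s}\Big|\int_0^uf(\eta_r)\,dr\Big|\,\Big\|_{L^p}\lesssim\|h\|_{L^p}+\sqrt s\,\|\nabla h\|_{L^p},\qquad h=(s^{-1}+S)^{-1}f .
\end{equation}
For $p=2$ and $s\asymp t$ the right side is $O(\sqrt t\,\|f\|_-)$.

\subsection{Approximate correctors}

Let $\cD$ be the space of $\psi\in\cH_+$ of finite degree supported in $\{|P|\ge K\sqrt\lambda/2\}$. Put $r_*=\sqrt\lambda\exp(L^{3/4})$. Call a function \emph{local} if it has degree at most $\sqrt L$ and depends only on the white noise in the disc $\{|x|\le1/r_*\}$. Let $\eps=\ell^{-1/5}$ in the isotropic case. In the non-isotropic case let $\eps=L^{-1/7}$ and $i=1$.

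\begin{proposition}\label{p:main}
There is $\psi\in\cD$ with $\|H\psi-\varphi\|_-\lesssim\eps\sqrt\Lambda$. Moreover, $\|\chi\|_+^2=\Lambda(1+O(\eps))$, and $\nabla\chi$ is within $o(\sqrt\Lambda)$ in $L^2$ of a local function.
\end{proposition}

We prove this in Section \ref{s:comp}.

\begin{proof}[Proof of Theorems \ref{thm:iso} and \ref{thm:aniso}]
By conditioning on $\omega$, taking the real part and cutting off large $|P|$, we may assume that $\psi=\psi_i$ is a real random variable in $\operatorname{Dom}S\subset L^2(\mu)$. In the non-isotropic case put $\psi_2=0$. By \eqref{ito},
\[
X_i(s)=Y_i(s)+\psi_i(\eta_0)-\psi_i(\eta_s)+\int_0^s(\varphi_i+G\psi_i)(\eta_u)\,du,\qquad dY_i=\sqrt2\,(e_i+\nabla\psi_i)(\eta)\cdot dB .
\]
The support of $\psi$ makes $\lambda\|\psi\|^2$ negligible. By \eqref{max}, the integral is $O(\eps\sqrt{t\Lambda})$ in $L^2$, uniformly over times $O(t)$. By \eqref{chi}, $\|\nabla\psi\|^2=\Lambda(1+O(\eps))$. Since $\E Y_i(t)^2=2t(1+\|\nabla\psi_i\|^2)$, both variance formulas follow.

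Next consider the brackets of $Y$. Replace $e_i+\nabla\psi_i$ by its local approximation $\Psi_i$. This changes the normalized brackets by $o(1)$ in $L^1$. Let $f$ be $\Psi_i\cdot\Psi_j$ minus its mean. Hypercontractivity \cite{Jan} gives $\|f\|\lesssim3^{\sqrt L}\Lambda$. Translates of $f$ more than $2/r_*$ apart are independent, so its spectral density is $O(r_*^{-2}\|f\|^2)$. Hence
\[
\|f\|_-^2\lesssim Lr_*^{-2}\|f\|^2=o(t).
\]
Conditioning on $\omega$ preserves both this bound and the $L^1$ approximation. By \eqref{max}, the normalized brackets differ from their means by $o(1)$ in probability. The normalized mixed mean tends to zero: in the isotropic case because $\nabla\chi_1\perp\nabla\chi_2$ by reflection symmetry, and in the other case because $\nabla\psi_1$ is centred. The functional limit theorem for continuous martingales \cite[Chapter 7]{EK} now gives the asserted limit for $Y$.

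Finally, take a time grid of mesh $t/L^3$. The maximum of $|\psi(\eta_s)|$ over $O(L^3)$ grid points is $o(\sqrt t)$ in $L^2$. By \eqref{max} with $p=4$ and $f=\varphi_i$, the oscillation of $X$ over one grid interval has fourth moment $O(t^2L^{-4})$. So the largest of these oscillations is $o(\sqrt t)$ in probability. Since the rescaled $Y$ is tight, the rescaled difference $X-Y$ tends to zero in probability, uniformly on compact intervals.
\end{proof}

\section{Computations}\label{s:comp}

All operators are now applied in degrees at most $3L^2$. We write $f\simeq f'$ if $\|f-f'\|_-$ is negligible. By \eqref{crude}, changing $\psi$ negligibly in $\cH_+$ changes $H\psi$ negligibly in $\cH_-$.

Subsections \ref{ss:lead} and \ref{ss:chain} apply to both models. In them $\gamma$ may be replaced by $\zeta\gamma$, for any radial $0\le\zeta\le1$. Also $\lambda$ may be replaced by any number in $[\lambda,1/2]$, with $L$ and $K$ unchanged.

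\subsection{Leading particles}\label{ss:lead}

Say that $q\in\sigma$ \emph{leads} $\sigma$ if $|q|\ge K\jp{P(\sigma\setminus q)}$. Let $\cR$ be the set of configurations without a leader. Put $\sB F(\sigma)=g(q)\cdot F(\sigma\setminus q)$ if $q$ is the only leader of $\sigma$, and $\sB F(\sigma)=0$ if there is no unique leader.

Call $q$ \emph{bad} for $\rho$ if some $p\in\rho$ leads $\rho\cup q$. Then $|P(\rho)+q-p|\le|p|/K$, so
\begin{equation}\label{bad}
\int_{q\text{ bad}}\jp{P(\rho)+q}^{-2}dq\lesssim N(\rho)K^{-2}.
\end{equation}
By \eqref{cs}, the creation of bad particles is a negligible operator $L^2\to\cH_-$. Up to such an operator,
\begin{equation}\label{split}
a^*\cdot F=\sB F+\mathbf 1_\cR\,a^*\cdot F .
\end{equation}

Let $\delta$ be a radial function with $1\le\delta\lesssim L$ and $|r\delta'(r)|\lesssim1$, and let $r\ge0$. Put
\[
m(q)=\frac{\ind{|q|\ge r}}{\delta(q)|q|^2}\ \text{ (isotropic)},\qquad m(q)=\frac1{q_2^2+\delta(q)q_1^2}\ \text{ (non-isotropic)},
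\]
\[
\mathsf T_mF(\sigma)=\sum_{q\text{ leads }\sigma}m(q)\,g(q)\cdot F(\sigma\setminus q).
\]
For a vector $F$, let $\bar F=F$ in the isotropic case and $\bar F=F_1$ in the other case.

We equip $\{P=0\}$ with the measure $d_0\sigma$ obtained by disintegrating $d\sigma$ with respect to $dP$. Thus $\int\sum_{q\in\sigma}f(\sigma\setminus q)\,d_0\sigma=\int f\,d\rho$ for $f$ vanishing at $\emptyset$. In the isotropic case define the \emph{charge} of $\psi$ as the restriction of $-A_+\psi$ to this set:
\[
\sQ\psi(\sigma)=\sum_{q\in\sigma}|q|\gamma(q)\psi(\sigma\setminus q),\qquad P(\sigma)=0 .
\]
It satisfies $\|\sQ\psi\|\lesssim\|(N+1)^{1/2}P\psi\|$.

\begin{lemma}\label{l:flat}
Let $\psi=\mathsf T_mF$. Up to a negligible multiple of $\|F\|$,
\[
\|\mathbf 1_\cR A_+\psi\|_-\lesssim\sqrt\ell\,\|\bar P\psi\| .
\]
In the isotropic case, $\|\sQ\psi\|$ is a negligible multiple of $\|F\|$.
\end{lemma}

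\begin{proof}
$A_+\psi(\sigma)$ is the sum, over ordered pairs $(q,q')$ in $\sigma$, of
\[
\big(g(q')\cdot(P+q)\big)\,m(q)\,\big(g(q)\cdot F(\rho)\big)\,\ind{|q|\ge K\jp P},\qquad\rho=\sigma\setminus\{q,q'\},\quad P=P(\rho).
\]
Each term is $O(\gamma(q)\gamma(q')|F|/|q|)$, and on $\cR$ we have $|q'|\le2K|q|$. Put $\epsilon=K^{-1/4}$. The terms with $|q'|\le\epsilon|q|$ are negligible by \eqref{cs}.

In the region $|q+q'|\le\epsilon\min(|q|,|q'|)$, add the terms $(q,q')$ and $(q',q)$. They share the factor $\gamma(q)\gamma(q')$, and $q\mapsto(e(-q)\cdot q)m(q)e(q)$ is odd. So their sum gains a factor $O(L\epsilon)$, unless $|q|$ is within relative distance $O(\epsilon)$ of $r$ or $K\jp P$. Those annuli have measure $O(\epsilon)$ for $dq/|q|^2$. This region is therefore negligible. The same computation with $q'=-P-q$ proves the claim about $\sQ\psi$.

In the remaining region, discard a term if $\sigma$ contains another pair whose removal leaves a total momentum of modulus at most $|P|$. In that event, one of $q$, $q'$, $q+q'$ lies within $2|q|/K$ of one of $O(N^2)$ points determined by $\rho$. All three vectors have length at least $\epsilon|q|/2$. The event therefore has negligible measure for $\gamma(q)^2|q|^{-2}|q+q'|^{-2}dq\,dq'$, and the discarded terms are negligible.

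Now at most one unordered pair contributes to each $\sigma$, so no factor $N$ is lost on squaring. The integral of $|q+q'|^{-2}$ over the remaining $q'$ is $O(\log K)$. By \eqref{bad}, the integral over $(\rho,q)$ that is left equals $\|\bar P\psi\|^2$, up to a negligible error.
\end{proof}

\subsection{Chains}\label{ss:chain}

Suppose that the cutoff $\zeta$ vanishes for $|q|>K$. Let $1\le\nu\le L$, with $\nu=1$ in the non-isotropic case. Take $r=0$ in $m$, and let $\delta$ solve $\delta(s)=\nu+\int_{|q|\ge s}m\,g_1^2\,dq$. In the two models this means, respectively,
\begin{equation}\label{ode}
\delta(s)^2=\nu^2+2\pi\int_s^\infty\gamma(r)^2\frac{dr}r,\qquad\delta(s)^{3/2}=1+3\pi\int_s^\infty\gamma(r)^2\frac{dr}r .
\end{equation}
Put $\delta_*=\delta(\sqrt\lambda)$. Define $u$ and $F$, degree by degree, by
\[
u=\mathsf T_mF,\qquad F=e_i\mathbf 1_{\emptyset}+Pu .
\]
They are supported on \emph{chains}: configurations in which each particle is at least $K/2$ times longer than the preceding one. Chains have at most $L$ particles.

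Integrate out the directions of the particles, starting with the longest. This shows that the image of $|\bar F|^2d\sigma$ under taking moduli is at most $C\sum_n\mathsf n^{\otimes n}/n!$, a multiple of a Poisson law. The intensity on $[\sqrt\lambda,\infty)$ and the resulting bound are
\begin{equation}\label{poisson}
\begin{aligned}
\mathsf n&=|d\log\delta|,&\|F\|^2&\lesssim\delta_*/\nu&&\text{(isotropic)},\\
\mathsf n&=\tfrac12|d\log\delta|,&\|F_1\|^2&\lesssim\delta_*^{1/2}&&\text{(non-isotropic)}.
\end{aligned}
\end{equation}
In the second line we used $\int_0^{2\pi}\cos^2\theta\,(\sin^2\theta+\delta\cos^2\theta)^{-2}d\theta=\pi\delta^{-3/2}$. For the full vector $F$ in that model, only the longest particle changes: its intensity is $O(|d\delta|)$. Thus $\|F\|^2\lesssim\int_1^{\delta_*}(\delta_*/\delta)^{1/2}d\delta\lesssim\delta_*$.

Let $\osc_rf$ be the supremum of $\|f_n(\cdot+h)-f_n\|$ over all degrees $n$ and all $h=(h_1,\dots,h_n)$ with $|h_j|\le r$. On $\{P=0\}$ we require $\sum h_j=0$. In position space the shift is multiplication by $e^{i\sum h_j\cdot x_j}$. Averaging over one $h_j$ at a time shows:
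\begin{equation}\label{local}
\text{if $f$ has degree at most $\sqrt L$ and $\osc_{r_*}f$ is negligible, then $f$ is negligibly close to a local function.}
\end{equation}

\begin{lemma}\label{l:chain}
(a) We have $(g_i,u)=\delta(K\sqrt\lambda)-\nu$ and $\|(\lambda+\nu S-A)u-g_i\|_-\lesssim\ell\,\|\bar F\|$.

(b) Let $\lambda=1/t$, and let $\zeta$ be the indicator of a disc of radius in $[\lambda^{1/4},K]$. Then $F$ is within $o(\sqrt{\delta_*/\nu})$ of a function $F'$ of degree at most $L^{1/3}$ for which $\osc_{r_*}F'$ is negligible.
\end{lemma}

\begin{proof}
(a) The first identity is the equation for $\delta$. By \eqref{split} and its adjoint,
\begin{align*}
A_+u+g_i&\simeq\big(\nu|P|^2+(\delta(P)-\nu)|\bar P|^2\big)u+\mathbf 1_\cR(A_+u+g_i),\\
A_+^*u&\simeq\big(\delta(K\jp P)-\nu\big)|\bar P|^2u .
\end{align*}
Moreover $\lambda u\simeq0$, $\|\mathbf 1_\cR g_i\|_-^2\lesssim\ell$, and $|\delta(K\jp P)-\delta(P)|\lesssim\ell$ on the support of $u$. Lemma \ref{l:flat} bounds the remaining term.

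(b) Keep only the chains with at most $L^{1/3}$ particles, all longer than $\sqrt\lambda\exp(2L^{3/4})$. The loss is as claimed, since $\mathsf n$ has total mass $O(\ell)$ and gives mass $O(L^{-1/4})$ to the excluded interval. On the remaining chains $|F|\le\prod_jC|q_j|^{-1}$, and this bound has squared norm at most $(CL)^{L^{1/3}}$. A shift by $r_*$ changes $F'$ by at most $\exp(-L^{3/4}/2)$ times the bound, unless some $|q_j|$ is within that relative distance of one of its cutoffs. Both contributions are negligible.
\end{proof}

\subsection{An a priori bound, isotropic model}

Until Subsection \ref{ss:aniso} the model is isotropic. Define
\[
D(r)^2=\ell+2\pi\int_r^\infty\gamma(s)^2\frac{ds}s,\qquad W^2=\lambda+D(\jp P)|P|^2,\qquad T=W^{-1}\sB PW^{-1}.
\]
Call $w$ \emph{admissible} if $\|w\|_+\le1$, and $|(w,H\psi)|\le\|\psi\|_+$ for every $\psi\in\cD$ with no component of degree one.

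\begin{lemma}\label{l:root}
If $w$ is admissible and $y=Ww$, then
\[
\|\ind{N\le L^2}(y-T^2y)\|^2\lesssim\ell^{1/2},\qquad\|\ind{N\le L^2}y\|^2\lesssim\ell^{3/2}.
\]
\end{lemma}

The point is that the first bound is $o(\ell)$, while $\log\log(1/|P|)$ ranges over an interval of length of order $\ell$.

\begin{proof}
Since $\|y\|^2\lesssim\sqrt L$, there is $n\in[L^2,2L^2]$ with $\|y_{n+1}\|^2+\|y_{n+2}\|^2\le1$. Let $\tilde w$ and $\tilde y$ be the parts of degree at most $n$. For $r=0$ or $r\ge\sqrt\lambda$, put $T_r=\ind{|P|\ge r}T$. By \eqref{bad} and the definition of $D$, the operator $T_r^*T_r$ is multiplication by
\begin{equation}\label{TT}
|P|^2W^{-2}\big(D(r\vee K\jp P)-\sqrt\ell+\text{negligible}\big).
\end{equation}
In particular $T$ is a contraction. Note also that $D(s)-D(Ks)\lesssim\sqrt\ell$.

Test with $\psi=W^{-1}T_r\tilde y\in\cD$. Up to a negligible error in $\cH_+$, this is $\mathsf T_m(P\tilde w)$ with $\delta=D$. Also
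\[
\|\psi\|_+^2\lesssim Z:=\int|P\tilde w|^2\log\big(D(\jp P)/\sqrt\ell\,\big)\,d\sigma .
\]
By \eqref{split}, and up to negligible errors,
\[
(w,A_+^*\psi)=\|T_r\tilde y\|^2,\qquad (w,A_+\psi)=(y,TT_r\tilde y)+(w,\mathbf 1_\cR A_+\psi).
\]
Admissibility and Lemma \ref{l:flat} therefore give
\[
\|T_r\tilde y\|^2-(y,TT_r\tilde y)\lesssim\sqrt\ell\,(1+\sqrt Z).
\]
In the scalar product we may replace $y$ by $y^r=\ind{|P|\ge r,\,N\le n+2}\,y$. By \eqref{TT},
\[
\|y^r\|^2-\|T_r\tilde y\|^2\le C\sqrt\ell-D(r)\|\ind{|P|<r}P\tilde w\|^2,
\]
where the last term is absent for $r=0$. Expanding the square and using $\|T\|\le1$, we get
\begin{equation}\label{key}
\|y^r-TT_r\tilde y\|^2+D(r)\|\ind{|P|<r}P\tilde w\|^2\lesssim\sqrt\ell\,(1+\sqrt Z).
\end{equation}
Hence $E(s):=\|\ind{D(\jp P)>s}P\tilde w\|^2\lesssim s^{-1}\sqrt\ell\,(1+\sqrt Z)$ for $s>\sqrt\ell$. It follows that
\[
Z=\int_{\sqrt\ell}^\infty E(s)\,\frac{ds}s\lesssim1+\sqrt Z,
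\]
so $Z\lesssim1$. The first claim is now \eqref{key} with $r=0$. The second follows by integrating $E(s)$ up to $D(\sqrt\lambda)\lesssim\sqrt L$.
\end{proof}

\subsection{The hard modes}

Let $M\in[L^{1/20},L^{1/10}]$. All estimates will be uniform in $M$. Put
\[
\kappa=e^{-M},\qquad\kappa_j=\kappa K^{-20-j}\quad(j=0,1,2),\qquad R=\ell^{20}.
\]
With $\tau(s)=\min(1,(2-s)_+)$, define
\[
\zeta(q)=\big(1-\tau(K|q|/\kappa)\big)\big(1-\tau(K\gamma(q))\big),\qquad g^\hh=\zeta g .
\]
On the support of $\zeta$ we have $\kappa/K\le|q|\le K/2$ and $\gamma\ge1/K$. Also $\|\nabla g^\hh\|_\infty\lesssim K/\kappa$ and $\|\nabla g^\hh\|_2\lesssim K$. A superscript $\hh$ indicates that $g$ is replaced by $g^\hh$. From now on $\sQ$ is formed with $\zeta\gamma$. Write $\|\phi\|_\kappa^2=(\phi,(\kappa^2+S)\phi)$.

For $j=1,2$, let $\phi^j$ be the Lax--Milgram solution of the following equation with penalized charge, compressed to degrees $1\le N\le M^2$:
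\begin{equation}\label{hard}
\mathcal L\phi^j:=\big(\kappa^2+S-A^\hh+\sqrt M\,\sQ^*\sQ\big)\phi^j=g_j^\hh .
\end{equation}
Its particles lie in the support of $\zeta$. By $O(2)$ symmetry, $(g_k^\hh,\phi^j)=(\nu-1)\ind{j=k}$ for some $\nu\ge1$. We usually omit $j$, and put $Q=\sQ\phi$ and $\xi=\sqrt M\,Q$. Then
\begin{equation}\label{energy}
\|\phi\|_\kappa^2+\sqrt M\,\|Q\|^2=\nu-1,\qquad\|N^{1/2}\phi\|_\kappa^2\lesssim M\nu .
\end{equation}
The second bound follows from Lemma \ref{l:tail} with $\kappa^2$ in place of $\lambda$. That lemma also shows that the top degree component of $\phi$ is negligible in $\|\cdot\|_\kappa$. Let $N_r$ count the particles of modulus at most $r$.

\begin{lemma}\label{l:hard}
\begin{enumerate}
\item[(a)] $\ell^{-2}\sqrt M\lesssim\nu\lesssim\ell^2\sqrt M$.
\item[(b)] $\|N_r^{1/2}\xi\|^2\lesssim(r/\kappa)^2M\nu$.
\item[(c)] $\|\ind{|P|\ge\kappa_1/2}|P|^{-1}\kappa^2\phi\|^2\lesssim\ell M\nu$.
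\item[(d)] Each of $\kappa\phi$, $P\phi$, $a^\hh\phi$ and $Q$ has $\osc_{L\kappa_0}=O(L^CK^{-5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u$ be the chain with parameters $\kappa^2$, $\zeta\gamma$, $1$ in place of $\lambda,\gamma,\nu$. Then $(g_j^\hh,u)\asymp\sqrt M$. By Lemmas \ref{l:flat} and \ref{l:chain}, $\mathcal Lu-g_j^\hh$ is $O(\ell M^{1/4})$ in the norm dual to $\|\cdot\|_\kappa$. The function $-(-1)^N\phi$ solves the adjoint of \eqref{hard}. Pairing it with $\mathcal Lu$ gives
\[
(g_j^\hh,u)=\nu-1+O(\ell M^{1/4}\sqrt\nu),
\]
which implies both bounds.

(b) Put $\mathcal E=\|N_r^{1/2}\phi\|_\kappa^2+\sqrt M\|N_r^{1/2}Q\|^2$, and test \eqref{hard} with $N_r\phi$. The commutators of $N_r$ with $A_+^\hh$ and $\sQ$ create only particles with $|q|\le r$. Schwarz's inequality gives
\[
\mathcal E\lesssim r\|N_r^{1/2}\phi\|(1+\|P\phi\|)+\sqrt M\,r\|\phi\|\,\|N_r^{1/2}Q\|\lesssim(r/\kappa)M^{1/4}\sqrt{\nu\mathcal E}.
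\]
Finally, $\|N_r^{1/2}\xi\|^2\le\sqrt M\,\mathcal E$.

(c) The region $|P|\ge\kappa$ contributes at most $\nu$. On $\kappa_1/2\le|P|\le\kappa$, use
\[
\kappa^2\phi=g^\hh-S\phi+A_+^\hh\phi-\sQ^*\xi-P\cdot a^\hh\phi .
\]
The integral of $|P|^{-2}$ over this annulus is $O(\ell)$. So the first three terms contribute $O(\ell M\nu)$, by \eqref{cs} and \eqref{energy}. The fourth contributes $O(\|N_\kappa^{1/2}\xi\|^2)=O(M\nu)$. In $a^\hh\phi$, the modes $|q|\le2K\kappa$ contribute $O(\ell\|N^{1/2}\phi\|_\kappa^2)$ by Schwarz's inequality. Longer $q$ are leaders. By \eqref{bad} they cost no factor $N$, and they contribute $O(M\nu)$.

(d) Pass to the positions $x_1,\dots,x_n$ of the particles, and add the point $x_0=0$. Regard functions as translation invariant functions of $(x_0,\dots,x_n)$, so that $P$ acts as a derivative in $x_0$. Let
\[
\theta=\min\big(1,\,\kappa K^{-11}\operatorname{diam}\{x_0,\dots,x_n\}\big).
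\]
Then $\|[P,\theta]\|\lesssim\kappa K^{-11}$. Adding a point $x$ changes the diameter by at most $|x-x_0|$, so
\[
\|[a^\hh,\theta]\|\lesssim M\kappa K^{-11}\|\nabla g^\hh\|_2\lesssim M\kappa K^{-10},
\]
and likewise $\|\theta g^\hh\|\lesssim\kappa K^{-10}$.

Next, $\|[g^\hh(P),\theta]\|\lesssim K^{-5}$. Indeed, mollify $g^\hh$ at scale $\kappa K^{-6}$ with a kernel whose Fourier transform has compact support. The error is $O(K^{-5})$. The mollified operator is bounded and connects only points where $\theta$ differs by $O(K^{-5})$. Splitting into level sets of $\theta$ of that width bounds its commutator by $O(K^{-5})$.

Finally,
\[
\sQ^*\sQ=(P\cdot g^\hh(P))\Big(1+\sum_kE_k\Big)(g^\hh(P)\cdot P),
\]
where $E_k$ exchanges $x_0$ and $x_k$ and hence commutes with $\theta$. Since $\mathcal L\theta\phi=\theta g^\hh+[\mathcal L,\theta]\phi$, coercivity and \eqref{crude} give $\|\theta\phi\|_\kappa\lesssim L^CK^{-5}$.

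On the support of $1-\theta$, a momentum shift of size $L\kappa_0$ multiplies by $1+O(L^2K^{-9})$. This proves the claim for $\kappa\phi$ and $P\phi$. For $a^\hh\phi$ and $Q$ it follows from the adjoint of \eqref{crude} and the Lipschitz bound on $g^\hh$.
\end{proof}

\subsection{Removing the charge}

We now construct a function $v$ with the same charge as $\phi$, for which $Hv$ can be estimated without factors of $N$. Each configuration shares its charge among its particles, favouring those that are strongly coupled. Two sharing rules are needed, because $\gamma$ is not bounded below.

Fix $c_0\in(0,1)$ with $\gamma\ge\gamma(0)/2$ on $[0,2c_0]$. Call $q$ \emph{small} if $|q|\le c_0$ and \emph{large} otherwise. Put
\[
b(q)=\frac{|q|}{1+|q|},\qquad\alpha=\gamma^2b,\qquad\alpha_1=\alpha\,\ind{|q|\le c_0}.
\]
Fix $c_1\in(0,1/2)$ with $\alpha>2c_1$ on $[c_0/2,2c_0]$. For $P(\sigma)=0$ write
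\[
\bar\alpha=\alpha(\sigma),\qquad\bar\alpha_1=\alpha_1(\sigma),\qquad\mathsf t=\sqrt{\log(e+1/\bar\alpha_1)}\in[1,\infty],\qquad\vartheta=\tau(\bar\alpha\,\mathsf t/c_1).
\]
Where $\vartheta\ne1$ we have $1/\bar\alpha\lesssim\mathsf t$. Where $\vartheta\neq0$ we have $\bar\alpha\,\mathsf t\le2c_1$, and no particle has modulus in $[c_0/2,2c_0]$. Define $v=v_{\rm I}+v_{\rm II}$ by
\[
v_{\rm I}(\sigma\setminus q)=\frac{\gamma(q)}{1+|q|}\,\frac{(1-\vartheta)Q(\sigma)}{\bar\alpha},\qquad
v_{\rm II}(\sigma\setminus q)=\ind{|q|\le c_0}\frac{\gamma(q)}{1+|q|}\,\frac{\vartheta\,Q(\sigma)}{\bar\alpha_1}.
\]
Then $|P|\ge\kappa/K$ on the support of $v$, and
\begin{equation}\label{neutral}
\sum_{q\in\sigma}|q|\gamma(q)v(\sigma\setminus q)=Q(\sigma).
\end{equation}
Let $\tilde A_+$ be the part of $A_+$ that creates particles with $\kappa_1\le|q|\le K$. Call a configuration \emph{marked} if it has no particle with $e^{-M/R}<|q|\le1/K$.

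\begin{lemma}\label{l:v}
\begin{enumerate}
\item[(a)] $\osc_{\kappa_0}(Pv)$ is negligible.
\item[(b)] Each of $Pv$, $av$ and $\ind{|P|>1/K}|P|^{-1}\tilde A_+v$ is the sum of a function of squared norm $O(\nu R^{-1/2})$ and a function of squared norm $O(\nu)$ supported on marked configurations.
\item[(c)] For $\kappa_1/2\le r\le1/K$, we have $\|\ind{r\le|P|\le1/K}W^{-1}\tilde A_+v\|^2\lesssim\nu D(r)/\sqrt M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The factor multiplying $Q$ in $Pv$ is $O(K)$. It changes by $O(L^CK^2\kappa_0/\kappa)$ when the particles move by $L\kappa_0$. So (a) follows from Lemma \ref{l:hard}(d).

For (b) and (c), recall that $\|Q\|^2\le\nu/\sqrt M$. On the support of $Q$ we have $\mathsf t\lesssim\sqrt M$ whenever $\bar\alpha_1>0$, and $\mathsf t\lesssim\sqrt{M/R}$ whenever $\sigma$ is unmarked. Subsets of marked configurations are marked.

\smallskip\noindent\emph{The gradient.} We have
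\[
\|Pv_{\rm I}\|^2=\int\sum_{q\in\sigma}\frac{\alpha(q)b(q)}{\bar\alpha^2}(1-\vartheta)^2Q^2\,d_0\sigma .
\]
Small $q$ contribute $O(\|Q\|^2)$, and likewise $\|Pv_{\rm II}\|\lesssim\|Q\|$. Large $q$ contribute at most $\int(1-\vartheta)^2Q^2/\bar\alpha$. Where $\bar\alpha_1>0$, use $1/\bar\alpha\lesssim\mathsf t$. Where $\bar\alpha_1=0$, the configuration is marked, and $Q^2\lesssim\bar\alpha\sum_q|P\phi(\sigma\setminus q)|^2$ by Schwarz's inequality. This proves (b) for $Pv$. We may take its marked part to be supported in $|P|>c_0$.

\smallskip\noindent\emph{Annihilation.} Put $q'=-P(\rho)-q$ and $\sigma=\rho\cup\{q,q'\}$. Symmetrizing in $q$ and $q'$ gives
\[
av_{\rm I}(\rho)=\frac12\int\gamma(q)\gamma(q')\,k(q,q')\frac{(1-\vartheta)Q(\sigma)}{\bar\alpha}\,dq,\qquad k(q,q')=\frac{e(q')}{1+|q|}+\frac{e(q)}{1+|q'|}.
\]
Schwarz's inequality with the weight $\alpha(q)\alpha(q')$ yields
\begin{equation}\label{ann}
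\|av_{\rm I}\|^2\le\|Q\|^2\sup_{|P|\le K}\int\frac{|k(q,q')|^2}{b(q)b(q')}\,dq\lesssim\ell\,\|Q\|^2 .
\end{equation}
To see the last bound, assume $|q|\le|q'|$. The integrand is $O(|P|^2/|q|^4)$ for $|q|\ge2|P|$, and $O\big(1/(|q|(1+|q|)b(P))\big)$ otherwise.

The same argument with $\alpha_1$ treats the annihilation of small $q'$ in $v_{\rm II}$. The square of the contribution of large $q'$ is at most a constant times
\[
\int\frac{dq}{\alpha(q)\bar\alpha_1\mathsf t}\ \cdot\int\alpha(q')\frac{\alpha(q)}{\bar\alpha_1}\,\mathsf t\,\vartheta^2Q^2\,dq ,
\]
where $q$ is small and $\sigma$ is in the support of $Q$. The second factor has $d\rho$-integral $O(\|Q\|^2)$, because $\bar\alpha\,\mathsf t\le1$. In the first factor, $\alpha(q)\asymp|q|$ and $\bar\alpha_1=\alpha_1(\rho)+\alpha(q)$. So it is bounded by a multiple of $\int dx/\big(x\sqrt{\log(e+1/x)}\big)$ over the range of $\bar\alpha_1$. This is $O(\sqrt M)$, and $O(\sqrt{M/R})$ if we restrict to unmarked $\sigma$. This proves (b) for $av$.

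\smallskip\noindent\emph{Creation.} Consider the two choices
\[
(\mathsf w,I,\iota)=\big(\ind{r\le|P|\le1/K}W^{-2},\,D(r),\,K^{-2}\big),\qquad(\mathsf w,I,\iota)=\big(\ind{|P|>1/K}|P|^{-2},\,\ell,\,1\big).
\]
In both, $\mathsf w\le|P|^{-2}$ and $\int_{|P|\le2K}\mathsf w\lesssim I$. For $|q|\le K$ it follows that
\[
b(q)\int_{|q'|\le K}\frac{\mathsf w(q'-q)}{b(q')}\,dq'\lesssim I,\qquad\int\gamma(q')^2\mathsf w(q'-q)\,dq'\lesssim\gamma(q)^2I+\iota .
\]
For the first bound split at $|q'|=|q|/2$. For the second use that $\gamma$ is Lipschitz. Now \eqref{cs} with the weight $\alpha$ gives
\[
\int\mathsf w\,|\tilde A_+v_{\rm I}|^2\,d\sigma\lesssim I\|Q\|^2+\iota\|Pv_{\rm I}\|^2,
\]
and the same holds for the restriction of $v_{\rm I}$ to any set.

With the weight $\alpha_1$, this bound also holds for the creation of small particles from $v_{\rm II}$. The creation of large particles from $v_{\rm II}$ leads to $|P|\ge c_0/2$. There \eqref{cs} with the weight $\alpha$, together with $\bar\alpha\le1$, gives $O(\ell\|Q\|^2)$.

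The first choice of $\mathsf w$ proves (c). Apply the second to the two parts of $v$ found above. Creating a particle with $|q'|\le1/K$ from $\{|P|>c_0\}$ is negligible, and any other creation keeps a configuration marked. This completes (b).
\end{proof}

\subsection{Proof of Proposition \ref{p:main}, isotropic model}

Call a particle \emph{soft} if $|q|\le\kappa_2$, and split $\sigma=\sigma_\so\cup\sigma_\hh$ into the soft particles and the rest. Let $g^\so=g\ind{|q|\le\kappa_2}$. Let $u,F$ be the chain for $g^\so$, with the value $\nu$ given by \eqref{hard}. By \eqref{ode}, \eqref{poisson} and Lemma \ref{l:hard}(a),
\[
\delta_*^2=\Lambda^2+O(\ell^4M),\qquad\|F\|^2\lesssim\Lambda/\nu .
\]
For $f=(f^1,f^2)$ put $F\otimes f(\sigma)=\sum_jF_j(\sigma_\so)f^j(\sigma_\hh)$. On its support $|P(\sigma_\so)|\le2\kappa_2$.

Let $\mathsf p$ be the probability density proportional to $|P|^{-2}$ on $\lambda^{1/3}\le|P|\le\lambda^{1/4}$. Let $\sigma_\hh^0$ be the translate of $\sigma_\hh$ with sum zero. Define
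\[
\Xi(\sigma)=-\mathsf p(P(\sigma))\sum_jF_j(\sigma_\so)\xi^j(\sigma_\hh^0),\qquad U_M=u+\ind{|P|\ge K\sqrt\lambda}\,F\otimes(\phi-v)+\Xi .
\]
Then $U_M\in\cD$. The indicator has a negligible effect in $\cH_+$, and we ignore it below. Integrating in the variables $(\sigma_\so,\sigma^0_\hh,P)$ gives $\|\Xi\|_+^2\lesssim\Lambda\sqrt M/L$. Lemma \ref{l:chain}(a) gives
\begin{equation}\label{value}
(\varphi,U_M)=\Lambda+O(\ell^2\sqrt M).
\end{equation}
Also $PU_M=F+F\otimes P(\phi-v)+o(\sqrt\Lambda)$ in $L^2$. Replace $F$ by $F'$ from Lemma \ref{l:chain}(b), and use Lemmas \ref{l:hard}(d) and \ref{l:v}(a) and \eqref{local}. We find that
\begin{equation}\label{Ulocal}
PU_M\text{ is within $o(\sqrt\Lambda)$ of a local function, uniformly in $M$.}
\end{equation}

\begin{lemma}\label{l:good}
For every admissible $w$ there is $M$ such that $|(w,HU_M-\varphi)|\lesssim\eps\sqrt\Lambda$.
\end{lemma}

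\begin{proof}
\emph{Choice of $M$.} Let $y$ and $z$ be $Ww$ and $Ww-T^2Ww$, restricted to $N\le L^2$. Put $J=[e^{-RM},e^{-M/R}]$. Let $\mathcal M$ be the set of marked configurations that have a particle with modulus in $J$.

Choose $\log M$ uniformly in $[\ell/20,\ell/10]$. A given configuration has $|P|\in J$ with probability $O(\log\ell/\ell)$. The same holds for membership of $\mathcal M$, which depends only on its longest particle of modulus at most $1/K$. The expectation of $M\ind{\kappa_1\le|P|\le K\kappa}$ is $O(1)$. By Lemma \ref{l:root} and Markov's inequality, some $M$ satisfies
\begin{equation}\label{good}
\|\ind{|P|\in J}z\|^2\lesssim\frac{\log\ell}{\sqrt\ell},\qquad\|\mathbf 1_{\mathcal M}w\|_+^2\lesssim\frac{\log\ell}\ell,\qquad\|\ind{\kappa_1\le|P|\le K\kappa}y\|^2\lesssim\frac{\ell^{3/2}}M .
\end{equation}
We use the first bound as follows. Suppose that $f$ has degree at most $L^2$, is supported in $\{|P|\in J\}$, and that $(T^*)^2W^{-1}f$ is negligible. Then, up to a negligible error,
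\begin{equation}\label{use}
|(w,f)|=|(z,W^{-1}f)|\lesssim\ell^{-1/4}\sqrt{\log\ell}\;\|W^{-1}f\| .
\end{equation}

\noindent\emph{The residual.} We claim that $HU_M-\varphi\simeq f_1+f_2+f_3+f_4$, where
\begin{align*}
f_1&=(\lambda+\nu S-A^\so)u-g_i^\so-F\otimes(g-g^\so-g^\hh),\\
f_2&=-\ind{|P|>\kappa_1}\kappa^2F\otimes\phi,\\
f_3&=H\Xi-F\otimes\sQ^*\xi,\\
f_4&=-(\lambda+S+A_+^*)(F\otimes v)+\ind{|P|>\kappa_1}A_+(F\otimes v).
\end{align*}
First, $Hu-\varphi=(\lambda+S-A^\so)u-g_i^\so-F\otimes(g-g^\so)$.

Next, $\|F\otimes\phi\|\le L^C/\kappa$ and $\|F\otimes v\|\le L^CK/\kappa$. Also
\[
\int_{|q|\le r}\frac{|P|^2\,dq}{\jp{P+q}^2}\lesssim Lr^2\quad(r\le1),\qquad\int_{\gamma\le2/K}\frac{\gamma(q)^2\,dq}{\jp{P+q}^2}\lesssim\frac LK ,
\]
and annihilation of the modes $|q|\le r$ has $L^2$ operator norm $O(r\sqrt N)$. It follows that
\[
A_+(F\otimes\phi)\simeq F\otimes A_+^\hh\phi,\qquad A_+^*(F\otimes\phi)\simeq P\cdot(F\otimes a^\hh\phi),\qquad A_+(F\otimes v)\simeq F\otimes\tilde A_+v .
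\]
On $\{|P|>\kappa_1\}$ we may replace $P$ by $P(\sigma_\hh)$, since $\kappa_2/\kappa_1=1/K$. There \eqref{hard} gives
\[
H(F\otimes\phi)\simeq F\otimes(g^\hh-\sQ^*\xi)+f_2 ,
\]
and the right side vanishes outside this region.

On $\{|P|\le\kappa_1\}$ the term $(\lambda+S)(F\otimes\phi)$ is negligible. The degree zero part of $a^\hh\phi$ contributes $(\nu-1)P\cdot F=(\nu-1)Su$. The rest of $a^\hh\phi$ has negligible norm on $\{|P|\le2\kappa_1\}$. This follows from Lemma \ref{l:hard}(d), since that disc has $\gtrsim K^2$ disjoint translates by vectors of length at most $\kappa_0$.

What remains in this region is $F\otimes(\tilde A_+v-A_+^\hh\phi)$. By \eqref{neutral}, the second factor vanishes on $\{P=0\}$. By Lemmas \ref{l:hard}(d) and \ref{l:v}(a), its norm on each set $\{P=h\}$ with $|h|\le2\kappa_1$ is negligible. Integration against $\jp P^{-2}dP$ costs only a factor $L$. This proves the claim.

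\smallskip\noindent\emph{The term $f_1$.} Up to a negligible part, $g-g^\so-g^\hh$ is supported in $\kappa_2<|q|\le2\kappa/K$. By \eqref{poisson}, chains with $|P(\sigma_\so)|>\kappa_2(1-1/K)$ have negligible weight. For the other chains, the integral of $|P(\sigma_\so)+q|^{-2}$ over this annulus is $O(\ell)$. With Lemma \ref{l:chain}(a), we get $\|f_1\|_-\lesssim\ell\sqrt{\Lambda/\nu}$.

\smallskip\noindent\emph{The term $f_2$.} It is negligible on $\{|P|>K\kappa\}$. On the rest of its support $D\asymp\sqrt M$. Lemma \ref{l:hard}(c) and the third bound in \eqref{good} give $|(w,f_2)|^2\lesssim\ell^{5/2}M^{-1/2}\Lambda$.

\smallskip\noindent\emph{The term $f_3$.} We have already bounded $\|(\lambda+S)\Xi\|_-=\|\Xi\|_+$. The number of soft particles has mean $O(\ell)$ under the Poisson law, and $\int\gamma(q)^2W(P+q)^{-2}dq\lesssim\sqrt L$. So \eqref{cs} gives
\[
\|W^{-1}A_+\Xi\|^2\lesssim\sqrt L\,M^2\,\Lambda\sqrt M/L\le\Lambda L^{-1/4}.
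\]
This suffices, because $\|y\|\lesssim\ell^{3/4}$.

In $a\Xi$, consider first the annihilation of a particle $q$ that is not soft. The density $\mathsf p$ forces $q=-P(\rho_\hh)+O(\kappa_2)$. By Lemma \ref{l:hard}(d), the contribution to $A_+^*\Xi$ is, up to a negligible error, $F\otimes\sQ^*\xi$ with $\gamma$ in place of $\zeta\gamma$. Restoring $\zeta$ is negligible, by Lemma \ref{l:hard}(b) with $r=2\kappa/K$. So this contribution cancels the second term of $f_3$.

There remains $f=P\cdot a^\so\Xi$. The annihilated particle $q$ satisfies $|P+q|\le\lambda^{1/4}$, so $D(\jp P)\gtrsim D(q)$. Jensen's inequality for $\mathsf p$, \eqref{poisson} and Lemma \ref{l:hard}(a) give
\[
\|W^{-1}f\|^2\lesssim\|\xi\|^2\,\frac\Lambda\nu\int\frac{\mathsf n(dr)}{D(r)}\lesssim\Lambda\sqrt M\int_0^\infty\frac{dx}{(\nu^2+x)\sqrt{M+x}}\lesssim\Lambda\log\ell ,
\]
where $x=\log(\kappa_2/r)$. On $\{|P|<e^{-RM}\}$ only $x\ge RM/2$ occurs, and the bound improves to $\Lambda R^{-1/2}$.

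On the rest of the support of $f$ we have $|P|\in J$, and there is no leader. Indeed, a leader would be a soft particle of nearly the same modulus as $q$, and a chain cannot contain both. So $T^*$ vanishes on this part, and \eqref{use} applies. Altogether, $|(w,f_3)|\lesssim\ell^{-1/4}(\log\ell)\sqrt\Lambda$.

\smallskip\noindent\emph{The term $f_4$.} Lemma \ref{l:v}(b) covers $(\lambda+S+A_+^*)(F\otimes v)$, and also the creation term on $\{|P(\sigma_\hh)|>1/K\}$. The marked parts are supported in $\mathcal M$, unless the chain has no particle longer than $e^{-RM}$. This event has Poisson probability $\nu/\delta(e^{-RM})\lesssim\ell^2R^{-1/2}$. By \eqref{good}, these terms contribute
\[
O\big(\ell R^{-1/4}+\sqrt{\log\ell/\ell}\,\big)\sqrt\Lambda .
\]
The rest of the creation term on $\{|P|>e^{-M/R}\}$ contributes $O(\ell^{3/4}R^{-1/4}\sqrt\Lambda)$, by Lemma \ref{l:v}(c).

There remains $f=\ind{\kappa_1<|P|\le e^{-M/R}}A_+(F\otimes v)$. Lemma \ref{l:v}(c) gives $\|W^{-1}f\|^2\lesssim\Lambda$, so it suffices to check the hypothesis of \eqref{use}. By \eqref{split} and \eqref{TT}, up to a negligible error,
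\[
(T^*)^2W^{-1}f=W^{-1}P\cdot\sB^*\big(\mathsf m(P)\,F\otimes v\big),
\]
with a radial function $0\le\mathsf m\le1$ satisfying $|P||\nabla\mathsf m|\lesssim1$. By \eqref{bad} we may drop the uniqueness of the leader in $\sB^*$.

The annihilated leader $q'$ is not soft. Symmetrize in $q'$ and $q=-P(\rho_\hh)-q'$, as for \eqref{ann}. Now $|q+q'|\le2|q'|/K$, and in $v_{\rm II}$ both particles are small. Since $e$ is odd, the symmetrized kernel $k$ is $O(K^{-1}(1+|q|)^{-1})$. The exception is an annulus of relative width $O(1/K)$ at the threshold for leading, where it is $O((1+|q|)^{-1})$. The integral in \eqref{ann}, over $\kappa/K\le|q|\le K$, is therefore negligible. So \eqref{use} applies, and the lemma is proved.
\end{proof}

Proposition \ref{p:main} now follows from three applications of Lemma \ref{l:good}.

First, by the Hahn--Banach theorem, the distance in $\cH_-$ from $\varphi$ to $H\cD$ equals $(w,\varphi)$ for some $w$ that has $\|w\|_+\le1$ and annihilates $H\cD$. This $w$ is admissible and $U_M\in\cD$, so the distance is $O(\eps\sqrt\Lambda)$.

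Second, $w=-(-1)^N\chi$ satisfies $(w,H\psi)=(\varphi,\psi)$ for $\psi\in\cH_+$ of finite degree. Thus $w/\|\chi\|_+$ is admissible. Since $(w,\varphi)=\|\chi\|_+^2$, we obtain
\[
\big|(\varphi,U_M)-\|\chi\|_+^2\big|\lesssim\eps\sqrt\Lambda\,\|\chi\|_+ .
\]
With \eqref{value}, this gives $\|\chi\|_+^2=\Lambda(1+O(\eps))$.

Third, let $\|f\|_-\le1$. Since $\|\psi\|_+\le\|H\psi\|_-$, there is $w$ with $\|w\|_+\le1$ and $(w,H\psi)=(f,\psi)$ for all $\psi\in\cH_+$ of finite degree. It is admissible, and $(w,\varphi)=(f,\chi)$ by Lemma \ref{l:tail}. Hence $|(f,U_M-\chi)|\lesssim\eps\sqrt\Lambda$ for some $M$. By convex separation, $\chi$ lies within $O(\eps\sqrt\Lambda)$ in $\cH_+$ of the convex hull of the functions $U_M$. Local functions form a linear space, so \eqref{Ulocal} gives the last assertion. \qed

\subsection{The non-isotropic model}\label{ss:aniso}

Let $u\in\cD$ be the chain with $\zeta=\ind{|q|\le K}$. The omitted modes have a negligible effect. By \eqref{ode}, \eqref{poisson} and Lemma \ref{l:chain}(a),
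\[
(\varphi,u)=\Lambda+O(\ell),\qquad\|Hu-\varphi\|_-\lesssim\ell\Lambda^{1/4}\lesssim\eps\sqrt\Lambda .
\]
Thus $\|u\|_+^2=(u,Hu)=\Lambda+O(\ell+\eps\sqrt\Lambda\,\|u\|_+)$, which gives $\|u\|_+^2=\Lambda(1+O(\eps))$. By Lemma \ref{l:chain}(b) and \eqref{local}, $Pu$ is within $o(\sqrt\Lambda)$ of a local function. Both statements pass to $\chi$ by \eqref{chi}. This proves Proposition \ref{p:main} with $\psi=u$, and completes the proof of Theorem \ref{thm:aniso}. \qed

\end{document}
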